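\documentclass[a4paper,12pt]{amsart}

\usepackage[textwidth=420pt,textheight=640pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textnormal{(\alph*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

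\title[Smooth inseparable images of surfaces]{Smooth inseparable images of the projective plane and of arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We study two characterizations of projective spaces in positive characteristic.
  R.~Lazarsfeld proved that a smooth image of $\PP^n$ under a separable morphism is again $\PP^n$.
  J.~Wahl proved in characteristic zero that only $\PP^n$ has an ample invertible subsheaf in its tangent bundle.
  In characteristic two, odd-dimensional quadrics show that neither separability nor characteristic zero can be dropped.
  In this paper we show that counter-examples exist in every characteristic $p>0$, and in every homeomorphism class of surfaces:
  each smooth projective surface has purely inseparable finite morphisms of degree $p^2$ onto smooth surfaces $Y$ such that
  $K_Y$ is ample, $K_Y^2$ is arbitrarily large, and $Y$ has a vector field vanishing on an ample divisor.
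  For $\PP^2$ we give explicit equations.
  Thus, for every $p$, infinitely many smooth surfaces of general type are finite images of $\PP^2$ and are universally homeomorphic to it.
\end{abstract}

\section{Introduction}

S.~Mori \cite{Mori} proved in every characteristic that projective spaces are the only smooth projective varieties with ample tangent bundle.
Over the complex numbers, two further characterizations are classical.
R.~Lazarsfeld \cite{Laz}, solving a problem of R.~Remmert and A.~Van de Ven, proved that a smooth projective variety of positive dimension which is the image of a morphism from $\PP^n$ is isomorphic to $\PP^n$.
J.~Wahl \cite{Wahl} proved that a smooth projective variety whose tangent bundle contains an ample invertible sheaf is a projective space.
The case of a vector field vanishing on an ample divisor is due to Mori and H.~Sumihiro \cite{MS}, and that of subsheaves of higher rank to M.~Andreatta and J.~Wi\'sniewski \cite{AW}.

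In characteristic $p>0$, Lazarsfeld's theorem remains true for separable morphisms \cite[V.3]{Kollar}.
A smooth quadric $Q$ of odd dimension $n\geq 3$ in $p=2$ is an exception to both characterizations, for a single reason: all of its embedded tangent spaces pass through one point.
This point gives a section of $T_Q(-1)$ \cite[p.~316]{Wahl}.
Moreover the projection $Q\to\PP^n$ from it is purely inseparable, so that $Q$ is in turn a finite image of $\PP^n$.
Some known results suggest that such exceptions are rare.
K.~Furukawa \cite{Furukawa} proved that these quadrics are the only non-linear smooth complete intersections of dimension $\geq 2$ with $H^0(T(-1))\neq0$.
O.~Fujino and H.~Sato \cite{FS} proved the theorem of Andreatta and Wi\'sniewski for toric varieties in any characteristic.
No quotient of $\PP^2$ by a purely inseparable morphism of degree $p$ is smooth (see R.~Ganong and P.~Russell \cite{GR}).

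In this paper we show that, on the contrary, exceptions occur for every $p$, and that they can be produced from any surface.
We work over an algebraically closed field $k$ of characteristic $p>0$.

\begin{thm}\label{thm:main}
  Let $X$ be a smooth projective surface over $k$, and let $d$ be an integer.
  Then there is a finite purely inseparable morphism $X\to Y$ of degree $p^2$ onto a smooth projective surface $Y$ with the following properties:
  \begin{enumerate}
  \item $K_Y$ is ample and $K_Y^2>d$;
  \item $Y$ has a nonzero vector field vanishing on an ample effective divisor $\Delta$; in particular $H^0(Y,T_Y(-\Delta))\neq0$;
  \item $H^1(Y,\sO_Y(-N))\neq0$ for some ample divisor $N$.
  \end{enumerate}
\end{thm}

Such a morphism is a universal homeomorphism, so it identifies the \'etale sites of $X$ and $Y$ \cite[VIII, 1.1]{SGA4}.
Hence the two surfaces have the same fundamental group, the same $\ell$-adic Betti numbers, and the same $c_2$.
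For the plane, the surfaces $Y$ can be written down.

\begin{thm}\label{thm:plane}
  Let $m\geq3$ be an integer with $m\equiv 3 \pmod p$.
  Let $\xi,\eta$ be affine coordinates on $\PP^2$, and let $Y_m$ be the normalization of $\PP^2$ in the field $k(\xi,\eta,z)$, where
  \begin{equation}\label{eq:plane}
    z^{p^2}=\xi+\eta^{pm-1}-\xi^{p(pm+m-3)}\eta^{p}.
  \end{equation}
  Then $Y_m$ is smooth, and there is a finite purely inseparable morphism $\PP^2\to Y_m$ of degree $p^2$.
  The surface $Y_m$ is simply connected of Picard number one, its canonical divisor is ample, and
  \[
  K_{Y_m}^2=\bigl((p^2-1)m-3p\bigr)^2,\qquad c_2(Y_m)=3.
  \]
  Properties \textnormal{(b)} and \textnormal{(c)} of Theorem~\ref{thm:main} hold for $Y_m$.
\end{thm}

Thus the problem of Remmert and Van de Ven has a negative answer in every positive characteristic, already for $n=2$, and the image need not even be rational.
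The same surfaces contradict the statements of Mori--Sumihiro and Wahl.
They also contradict the analogue of S.-T.~Yau's theorem \cite{Yau} that a complex projective surface homeomorphic to $\PP^2$ is isomorphic to it.
Other choices of $X$ give the following.

\begin{cor}\label{cor:main}
  In every characteristic $p>0$, the following hold.
  \begin{enumerate}
  \item For each integer $e$, there are smooth projective surfaces with ample canonical divisor, $c_2=e$, and arbitrarily large $c_1^2$. For $e\geq3$ they can be chosen simply connected.
  \item There are smooth projective surfaces with ample canonical divisor which are not uniruled and have a nonzero vector field.
  \end{enumerate}
\end{cor}

Special surfaces with some of these properties are well known.
The counter-examples of M.~Raynaud \cite{Raynaud} to Kodaira vanishing include surfaces of general type homeomorphic to ruled surfaces (see also \cite{Mukai}), and W.~Lang \cite{Lang} found vector fields on surfaces of this kind.
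L.~Szpiro \cite{Szpiro} constructed surfaces with fixed $c_2$ and unbounded $c_1^2$.
All of these are fibered over a curve of genus $\geq2$.
Part (b) of the corollary was obtained for $p=2$ by N.~Shepherd-Barron \cite{SB}, and was asked for $p>2$ by N.~Tziolas \cite[Problem~11.1]{Tziolas}.
The closest earlier work is that of T.~Ekedahl \cite{Ek88}, who studied minimal surfaces of general type with $H^1(\omega^{-1})\neq0$.
He showed that they occur only for $p=2$ and $\chi(\sO)=1$, as inseparable double covers of K3 or rational surfaces.
The surface $Y_3$ in $p=2$ belongs to his class, and no novelty is claimed for that member of the series.

The sections are arranged in the following way.
In \S\ref{sec:prelim} we recall when the quotient of a singular surface by a derivation is smooth.
In \S\ref{sec:cover} we take a cover $V\to X$ given by $w^p=f$, which is singular over the critical points of $f$.
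We add a multiple of $\partial/\partial w$ to the Hamiltonian vector field of $f$, and show that the quotient of $V$ by the sum is smooth, provided that $f$ satisfies a condition which we call admissibility.
The model for this step is the description of certain Enriques surfaces in $p=2$ as smooth quotients of singular double covers \cite{BM}.
The invariants of the quotient are computed in \S\ref{sec:invariants}.
In \S\ref{sec:plane} we exhibit admissible functions on $\PP^2$, which gives Theorem~\ref{thm:plane}.
For an arbitrary surface, we choose special rational coordinates in \S\ref{sec:coordinates}, and in \S\ref{sec:general} we show that a general member of a suitable linear system is admissible.
This gives Theorem~\ref{thm:main}.

\section{Derivations and inseparable covers}

\subsection{Preliminary}\label{sec:prelim}

Surfaces are integral, morphisms and derivations are over $k$, and points are closed points.
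Let $V$ be a normal projective surface with function field $E$.
The relative Frobenius morphism $V\to V^{(p)}$ identifies $k(V^{(p)})$ with $E^p$, and $[E:E^p]=p^2$.

A derivation $D$ of $E$ is said to be \emph{$p$-closed} if its kernel $E^D$ has index $p$ in $E$.
In this case we denote by $Y=V/D$ the normalization of $V^{(p)}$ in $E^D$.
It is a normal projective surface, and the natural morphism $\rho\colon V\to Y$ is finite and purely inseparable of degree $p$.
Identifying the underlying spaces, we have $\sO_Y=\sO_V\cap E^D$.

Let $P\in V$, and write
\[
S=\sO_{V,P},\qquad A=\sO_{Y,\rho(P)}.
\]
We call a multiple $D_0\in E\cdot D$ a \emph{generator at $P$} if $D_0(S)\subset S$ and $D_0t$ is a unit for some $t\in\fm_S$.
Let $T_{V/Y}$ be the sheaf of multiples of $D$ which preserve $\sO_V$.
If $D_0$ is a generator at $P$, then it is a basis of the stalk of $T_{V/Y}$.

The next two lemmas are standard when $V$ is smooth \cite{RS, Ek87}.
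We include proofs because our $V$ will be singular.

\begin{lem}\label{lem:quotient}
  Let $D_0$ be a generator at $P$, and let $t\in\fm_S$ be such that $D_0t$ is a unit.
  Then $S=\bigoplus_{i=0}^{p-1}At^i$.
  Moreover, $A$ is regular in each of the following cases:
  \begin{enumerate}
  \item $S$ is regular;
  \item $S$ has an ideal $I$ generated by two elements such that $D_0(I)\subset I$ and $\dim_kS/I=p$.
  \end{enumerate}
\end{lem}

\begin{proof}
  The derivation $\partial=D_0/D_0t$ acts as $d/dt$ on $E=\bigoplus_{i=0}^{p-1}E^Dt^i$.
  Let $J$ be a $\partial$-stable ideal of $S$, and take $g=\sum_{i=0}^{j}a_it^i\in J$ with $a_i\in E^D$ and $j<p$.
  Since $\partial^jg=j!\,a_j$, we have $a_j\in J$.
  Subtracting $a_jt^j$ and repeating, we obtain
  \[
  J=\bigoplus_{i=0}^{p-1}(J\cap A)\,t^i.
  \]
  The case $J=S$ is the first assertion.
  In particular $S$ is flat over $A$, and (a) follows from \cite[Theorem~23.7]{Matsumura}.

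  In case (b), taking $J=I$ gives $\dim_kA/(I\cap A)=1$.
  Hence $I\cap A=\fm_A$ and $I\simeq\fm_A\otimes_AS$.
  It follows that $\fm_A/\fm_A^2\simeq I/\fm_SI$, which has dimension at most $2$.
\end{proof}

\begin{lem}\label{lem:duality}
  Assume that $D$ has a generator at every point and that $Y$ is smooth.
  \begin{enumerate}
  \item The dualizing sheaf of $V$ is $\omega_V\simeq\rho^*\omega_Y\otimes T_{V/Y}^{\otimes(p-1)}$.
  \item If $D_1$ is a generator at $P$ with $D_1^p=0$, then $D_1s=1$ for some $s\in S$.
  \end{enumerate}
\end{lem}

\begin{proof}
  We keep the notation $t,\partial$ of the previous proof.
  The map $-\partial^{p-1}\colon S\to A$ takes the coefficient of $t^{p-1}$.
  Since $t^p\in A$, the pairing $(g,h)\mapsto\partial^{p-1}(gh)$ is perfect.
  Thus $\Hom_A(S,A)$ is a free $S$-module with basis $\partial^{p-1}$.

  The operators $1,\partial,\dots,\partial^{p-1}$ on $S$ are linearly independent over $S$.
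  Put $\Fil_i=\bigoplus_{j\leq i}S\partial^j$ for $i<p$.
  Since $(h\partial)^i\equiv h^i\partial^i$ modulo $\Fil_{i-1}$ for $h\in S$, this filtration does not depend on the generator, and $\Fil_i/\Fil_{i-1}$ is canonically the stalk of $T_{V/Y}^{\otimes i}$.
  We also have $\partial^{p-1}\circ g\equiv g\,\partial^{p-1}$ modulo $\Fil_{p-2}$ for $g\in S$.
  Therefore the composite
  \begin{equation}\label{eq:symbol}
    \Hom_A(S,A)\subset\Fil_{p-1}\longrightarrow\Fil_{p-1}/\Fil_{p-2}
  \end{equation}
  is an isomorphism of $S$-modules.
  These maps glue to $\mathscr{H}om(\rho_*\sO_V,\sO_Y)\simeq\rho_*T_{V/Y}^{\otimes(p-1)}$, and (a) follows by duality for the finite morphism $\rho$.

  In (b), the operator $D_1^{p-1}$ belongs to $\Hom_A(S,A)$, and its image under \eqref{eq:symbol} is a basis.
  Hence $D_1^{p-1}=\partial^{p-1}\circ h$ for a unit $h$, so it maps $S$ onto $A$.
  Choose $g\in S$ with $D_1^{p-1}g=1$, and put $s=D_1^{p-2}g$.
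\end{proof}

\subsection{Smooth quotient of a singular cover}\label{sec:cover}

Let $X$ be a smooth projective surface with function field $R$.
We fix $x,y\in R$ with $dx\wedge dy\neq0$, and write $dg=g_x\,dx+g_y\,dy$ for $g\in R$.
We consider the canonical divisor
\[
B:=\divi(dx\wedge dy),
\]
and fix two more divisors $L,M$ on $X$ satisfying
\begin{equation}\label{eq:LM}
  L\geq0,\qquad B+(p+1)L=pM.
\end{equation}
The second condition is an equality of divisors, not only of classes.
Sections of $\sO_X(pL)$ and $\sO_X(M)$ are regarded as elements of $R$.

For local computations, we take an affine open set $U\subset X$ on which $L$ and $M$ have equations $\lambda$ and $\mu$, and on which $\Omega_X^1$ has a basis $du,dv$ with $u,v\in\sO_X(U)$.
We write $dx\wedge dy=\kappa\,du\wedge dv$.
Then $\kappa$ is an equation of $B$, and
\[
\varepsilon:=\lambda^{p+1}\kappa/\mu^p
\]
is a unit on $U$ by \eqref{eq:LM}.
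For $f\in H^0(X,\sO_X(pL))$, we put $f_0:=\lambda^pf\in\sO_X(U)$.
Since $df_0=\lambda^pdf$, the form $df$ is a global section of $\Omega_X^1(pL)$.

\begin{defn}\label{def:admissible}
  We say that $f\in H^0(X,\sO_X(pL))$ is \emph{admissible} if:
  \begin{enumerate}[label=\textnormal{(A\arabic*)}]
  \item\label{A1} $f_x=b^p$ for some nonzero $b\in R$;
  \item\label{A2} the zero set $Z$ of $df\in H^0(X,\Omega_X^1(pL))$ is finite;
  \item\label{A3} for each component $\Gamma$ of $\Supp B$, we have $d(f_0|_\Gamma)=0$ in $\Omega^1_{k(\Gamma)/k}$.
  \end{enumerate}
\end{defn}

Let $f$ be admissible.
Since $f\notin R^p$, we have a field $E:=R(w)$ of degree $p$ over $R$ with $w^p=f$.
We put $w_0:=\lambda w$, so that $w_0^p=f_0$.
The schemes $\Spec\sO_X(U)[w_0]$ glue to a finite cover
\[
\pi\colon V\longrightarrow X
\]
with function field $E$.
The surface $V$ is a hypersurface in the total space of $\sO_X(L)$, and it is smooth outside $\pi^{-1}(Z)$.
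Hence $V$ is normal by \ref{A2} and Serre's criterion.
By adjunction,
\begin{equation}\label{eq:KV}
  \omega_V\simeq\pi^*\sO_X(B+(p-1)L).
\end{equation}

Let $\theta$ be the derivation of $R$ defined by $df\wedge dg=\theta(g)\,dx\wedge dy$, that is, $\theta g=f_xg_y-f_yg_x$.
Since $\theta f=0$, we may extend $\theta$ to $E$ with an arbitrary value at $w$.
Given $c\in H^0(X,\sO_X(M))$, we define a derivation $D$ of $E$ by
\[
D|_R=\theta,\qquad Dw=c^p.
\]
We also let $\delta$ be the derivation of $E$ with $\delta|_R=0$ and $\delta w=1$.

\begin{lem}\label{lem:pclosed}
  The derivation $D$ is $p$-closed, and
  \[
  E^D=E^p(z),\qquad\text{where } z:=b^pw-c^py.
  \]
  Moreover $D^p=0$, and $\delta$ restricts to a nonzero derivation of $E^D$.
\end{lem}

\begin{proof}
  We have $Dy=f_x=b^p\neq0$, and hence $Dz=0$.
  Since $\delta z=b^p\neq0$, we have $z\notin E^p$.
  Thus $E^p\subsetneq E^p(z)\subset E^D\subsetneq E$, and the first assertion follows from $[E:E^p]=p^2$.
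  The derivation $D^p$ kills $E^D$, and it kills $y$ because $D^2y=0$.
  As $E=E^D(y)$, we get $D^p=0$.
  Finally, $\delta$ preserves $E^p(z)$ since $\delta z\in E^p$.
\end{proof}

Next we clear the zeros and poles of $D$.
Over $U$, we put
\[
D_0:=\lambda^p\kappa D,\qquad\theta_0:=\lambda^p\kappa\,\theta.
\]
Then $df_0\wedge dg=\theta_0(g)\,du\wedge dv$ for $g\in R$.
Hence $\theta_0$ is a regular vector field on $U$, and its zero set is $Z\cap U$.

\begin{lem}\label{lem:regular}
  The function $\beta:=\theta_0(\lambda)/\lambda$ is regular on $U$, and
  \begin{equation}\label{eq:Dw}
    D_0w_0=\beta w_0+\varepsilon\,(\mu c)^p.
  \end{equation}
  In particular, $D_0$ preserves $\sO_V$ over $U$.
\end{lem}

\begin{proof}
  The formula follows from $D_0(\lambda w)=\theta_0(\lambda)w+\lambda^{p+1}\kappa c^p$.
  Let $\Gamma$ be a prime divisor meeting $U$, with uniformizer $t$, and let $a$ be its multiplicity in $L$.
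  Then $\beta-a\,\theta_0(t)/t$ is regular along $\Gamma$, which settles the case $p\mid a$.
  If $p\nmid a$, then $\Gamma\subset\Supp B$ by \eqref{eq:LM}.
  By \ref{A3}, $df_0$ is proportional to $dt$ along $\Gamma$.
  Thus $df_0\wedge dt$ vanishes on $\Gamma$, and $t$ divides $\theta_0(t)$.
  Hence $\beta$ has no pole.
\end{proof}

We say that $c$ is \emph{transversal} if $D_0w_0$ is nonzero at every point $P\in\pi^{-1}(Z)$.
Since $\theta_0$ vanishes at $\pi(P)$, this means exactly that $D_0$ is a generator at $P$.
So the condition does not depend on the local choices.

\begin{rem}\label{rem:transversal}
  By \eqref{eq:Dw}, the condition at $P$ excludes a single value of the linear form $c\mapsto(\mu c)(\pi(P))$ on $H^0(X,\sO_X(M))$.
  Since $Z$ is finite, a general $c$ is transversal whenever $|M|$ is base point free.
\end{rem}

\begin{prop}\label{prop:smooth}
  Let $f$ be admissible and let $c$ be transversal.
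  Then $D_0$ is a generator at every point over $U$, and $Y=V/D$ is a smooth projective surface.
\end{prop}

\begin{proof}
  Let $P\in V$ lie over $Q\in U$, and let $S=\sO_{V,P}$.
  If $Q\notin Z$, then $\theta_0$ does not vanish at $Q$, so $D_0$ is a generator at $P$.
  In this case $S$ is regular, and Lemma~\ref{lem:quotient}(a) applies.

  If $Q\in Z$, then $D_0$ is a generator at $P$ by transversality.
  Consider the ideal $I=\fm_QS$.
  It is generated by two elements, and $S/I=k[w_0]/(w_0^p-f_0(Q))$ has dimension $p$.
  Since $\theta_0$ vanishes at $Q$, we have $\theta_0(\fm_Q)\subset\fm_Q$, and hence $D_0(I)\subset I$.
  Thus Lemma~\ref{lem:quotient}(b) applies.
\end{proof}

\begin{rem}\label{rem:direction}
  To obtain a morphism from $X$ to $Y$, we carry out the construction on $X^{(p)}$ in place of $X$.
  Then $R=k(X)^p$, and $E$ is a subfield of $k(X)$ of index $p$.
  Since $V$ is the normalization of $X^{(p)}$ in $E$, the relative Frobenius morphism factors as $X\to V\to X^{(p)}$.
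  The composite $X\to V\to Y$ is finite and purely inseparable of degree $p^2$.
\end{rem}

\subsection{Canonical divisor, vector field, and cohomology}\label{sec:invariants}

We keep the assumptions of Proposition~\ref{prop:smooth}, and compare divisors on $X$ and $Y$ through the diagram
\[
X\xleftarrow{\ \pi\ }V\xrightarrow{\ \rho\ }Y.
\]
Both morphisms are finite of degree $p$.
Hence two divisors on $X$ and $Y$ with linearly equivalent pull-backs have the same self-intersection number, and one is ample if and only if the other is.

\begin{prop}\label{prop:invariants}
  The following hold.
  \begin{enumerate}
  \item $\rho^*K_Y\sim\pi^*\bigl(pB+(p^2-1)L\bigr)$.
  \item $\delta$ is a nonzero regular vector field on $Y$, and the divisorial part $\Delta$ of its zero scheme satisfies $\rho^*\Delta=\pi^*L$.
  \item If $B+pL$ is ample, then $H^1(Y,\sO_Y(-N))\neq0$ for an ample divisor $N$ with $\rho^*N=\pi^*(B+pL)$.
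  \end{enumerate}
\end{prop}

\begin{proof}
  (a) Since $\lambda^p\kappa D$ is a generator, $T_{V/Y}\simeq\pi^*\sO_X(-B-pL)$.
  By Lemma~\ref{lem:duality}(a) and \eqref{eq:KV}, the divisor $\rho^*K_Y$ is linearly equivalent to the pull-back of
  \[
  B+(p-1)L+(p-1)(B+pL)=pB+(p^2-1)L.
  \]

  (b) The derivation $\delta_0:=\delta/\lambda$ kills $R$ and sends $w_0$ to $1$, so it preserves $\sO_V$ over $U$.
  As $L\geq0$, the derivation $\delta=\lambda\delta_0$ also preserves $\sO_V$.
  By Lemma~\ref{lem:pclosed}, it induces a nonzero derivation of $\sO_Y=\sO_V\cap E^D$.

  Let $P\in V$ lie over $Q\in U\setminus Z$, and use the notation $S,A$ of \S\ref{sec:prelim}.
  Choose $t\in\fm_Q\subset\sO_{X,Q}$ with $\theta_0t$ a unit.
  By Lemma~\ref{lem:quotient}, $w_0=\sum_{i=0}^{p-1}a_it^i$ with $a_i\in A$.
  Since $\delta_0t=0$, we get $1=\sum_i\delta_0(a_i)t^i$, so that $\delta_0(a_0)$ is a unit of $S$.
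  Hence $\delta(A)$ generates the ideal $\lambda S$.
  On the other hand, $\delta(A)$ generates in $A$ the ideal of the zero scheme of $\delta$ on $Y$.
  Thus $\rho^*\Delta=\pi^*L$ outside a finite set, and therefore on the whole normal surface $V$.

  (c) The functions $\mu^p$ belong to $E^D$, and define a Cartier divisor $M'$ on $Y$ with $\rho^*M'=p\,\pi^*M$.
  We put $N:=M'-\Delta$.
  Then $\rho^*N=\pi^*(B+pL)$ by (b) and \eqref{eq:LM}, so $N$ is ample.

  Let $\nu\in E^D$ be a local equation of $N$.
  Then $D_1:=\nu D$ is a generator, and $D_1^p=\nu^pD^p=0$.
  Let $\sK\subset\rho_*\sO_V$ be the kernel of $D^2$.
  For a local section $g$ of $\sK$, we have $\nu Dg\in\sO_V\cap E^D=\sO_Y$.
  Hence $D$ maps $\sK$ to $\sO_Y(N)$.
  This map is surjective by Lemma~\ref{lem:duality}(b), and we obtain an exact sequence
  \[
  0\longrightarrow\sO_Y\longrightarrow\sK\xrightarrow{\ D\ }\sO_Y(N)\longrightarrow0.
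  \]
  A splitting would give a nonzero map $\sO_Y(N)\to\rho_*\sO_V$, that is, a nonzero section of $\sO_V(-\rho^*N)$.
  This is impossible because $\rho^*N$ is ample.
  So the extension class is a nonzero element of $H^1(Y,\sO_Y(-N))$.
\end{proof}

\section{Existence of admissible functions}

\subsection{Admissible functions on the plane}\label{sec:plane}

On $\PP^2$, a polynomial with two terms is sufficient.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
  Let $X=\PP^2$, with affine coordinates $x,y$ and line at infinity $H$.
  Then $B=-3H$.
  Since $m\equiv3\pmod p$, we can write $(p+1)m-3=pe$ with a positive integer $e$.
  We put
  \[
  L=mH,\qquad M=eH,\qquad f=x+y^{pm-1},\qquad c=x^e.
  \]
  Then \eqref{eq:LM} holds, $f\in H^0(X,\sO_X(pL))$, and $c\in H^0(X,\sO_X(M))$.

  Since $f_x=1$, condition \ref{A1} holds with $b=1$, and $df$ has no zero outside $H$.
  In the chart $u=1/y$, $v=x/y$, with $\lambda=u^m$, we have
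  \[
  f_0=u+u^{pm-1}v.
  \]
  Thus $f_0$ vanishes on $H=(u=0)$, which gives \ref{A3}.
  Moreover $df_0=du$ at each point of $H$ in this chart, because $pm-1\geq2$.
  The only remaining point $Q$ is the origin of the chart $u=1/x$, $v=y/x$.
  Hence $Z\subset\{Q\}$, and $f$ is admissible.

  In the latter chart, with $\lambda=u^m$ and $\mu=u^e$, we have
  \[
  f_0=u^{pm-1}+uv^{pm-1},\qquad\mu c=1.
  \]
  So $w_0$ vanishes at the point over $Q$, and \eqref{eq:Dw} shows that $D_0w_0$ takes the value $\varepsilon(Q)\neq0$ there.
  Hence $c$ is transversal, and $Y=V/D$ is smooth by Proposition~\ref{prop:smooth}.

  We now identify $Y$.
  By Lemma~\ref{lem:pclosed}, its function field is $E^p(z)=R^p(f,z)$, where $z=w-x^{pe}y$.
  Since $z^p=f-x^{p^2e}y^p$, this field equals $R^p(z)=k(\xi,\eta,z)$ with $\xi=x^p$ and $\eta=y^p$.
  Taking one more $p$-th power gives
  \[
  z^{p^2}=\xi+\eta^{pm-1}-\xi^{p^2e}\eta^p,
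  \]
  which is \eqref{eq:plane}.
  Since $Y$ is normal and finite over the plane $X^{(p)}$ with coordinates $\xi,\eta$, we have $Y=Y_m$.

  The divisors
  \[
  L=mH,\quad B+pL=(pm-3)H,\quad pB+(p^2-1)L=\bigl((p^2-1)m-3p\bigr)H
  \]
  are ample, because $m\geq3$ and $p^2-1>p$.
  Thus Proposition~\ref{prop:invariants} gives the assertions on $K_Y$, together with properties (b) and (c).
  Remark~\ref{rem:direction} gives the morphism $\PP^2\to Y$.
  As this is a universal homeomorphism, $Y$ is simply connected with $b_2(Y)=1$ and $c_2(Y)=3$.
  In particular its Picard number is one.
\end{proof}

\subsection{Choice of rational coordinates}\label{sec:coordinates}

Let $X$ again be an arbitrary smooth projective surface, with function field $R$.
Now $B$ may have many components, and \ref{A3} must be achieved along all of them without violating \ref{A1}.
We first adapt $y$ to $B$.
The idea of correcting a coordinate by terms which do not change the Jacobian is familiar from the construction of \'etale covers of affine spaces \cite{Kedlaya}.

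\begin{prop}\label{prop:coordinates}
  There exist $x,y\in R$ with $dx\wedge dy\neq0$ such that $\ord_\Gamma(y)$ is prime to $p$ for every component $\Gamma$ of the support of $\divi(dx\wedge dy)$.
\end{prop}

The proof uses the following alternative, which will be needed once more in \S\ref{sec:general}.

\begin{lem}\label{lem:valuation}
  Let $R'$ be a subfield of index $p$ in $R$ containing $R^p$, and let $\Gamma\subset X$ be a prime divisor with uniformizer $t$.
  Then exactly one of the following holds:
  \begin{enumerate}
  \item $R'$ contains a uniformizer of $\Gamma$;
  \item $\ord_\Gamma(R'\setminus\{0\})=p\ZZ$.
  \end{enumerate}
  In case \textnormal{(b)}, we have $R=\bigoplus_{i=0}^{p-1}R't^i$, and $R'\cap\sO_{X,\Gamma}\to k(\Gamma)$ is surjective.
\end{lem}

\begin{proof}
  The group $\ord_\Gamma(R'\setminus\{0\})$ contains $p\ZZ$, so it is $\ZZ$ or $p\ZZ$.
  In the second case, the nonzero terms of a sum $g=\sum_{i=0}^{p-1}a_it^i$ with $a_i\in R'$ have distinct orders modulo $p$.
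  Hence $1,t,\dots,t^{p-1}$ is a basis of $R$ over $R'$, and $\ord_\Gamma(g)$ is the least order of a term.
  If $g\in\sO_{X,\Gamma}$, then $a_0\in\sO_{X,\Gamma}$ and the other terms have positive order.
  So $g$ and $a_0$ have the same residue class.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coordinates}]
  Choose any $x,y_0\in R$ with $dx\wedge dy_0\neq0$, and let $\Gamma_1,\dots,\Gamma_r$ be the components of the support of the divisor of this form.
  The field $R'=R^p(x)$ has index $p$ in $R$ and does not contain $y_0$.

  For each $j$, there is $\psi_j\in R'$ such that $\ord_{\Gamma_j}(y_0+\psi_j)$ is prime to $p$.
  Indeed, in case (a) of Lemma~\ref{lem:valuation}, we take $\psi_j$ whose order is prime to $p$ and smaller than that of $y_0$.
  In case (b), we write $y_0=\sum_{i=0}^{p-1}a_it^i$ with $a_i\in R'$, and take $\psi_j=-a_0$.

  The valuations $\ord_{\Gamma_j}$ are pairwise inequivalent on $R'$, since they are so on $R^p$.
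  By the approximation theorem, there is $\psi\in R'$ with
  \[
  \ord_{\Gamma_j}(\psi-\psi_j)>\ord_{\Gamma_j}(y_0+\psi_j)\qquad(1\leq j\leq r).
  \]
  Then $y:=y_0+\psi$ has order prime to $p$ along every $\Gamma_j$.
  Since $d\psi\in R\,dx$, we have $dx\wedge dy=dx\wedge dy_0$, so the divisor has not changed.
\end{proof}

\subsection{General members of a linear system}\label{sec:general}

We fix $x,y$ as in Proposition~\ref{prop:coordinates}, and put $B=\divi(dx\wedge dy)$.
For an open set $U\subset X$, let $\sE(U)$ consist of the functions $g\in\sO_X(U)$ such that
\[
g_x\in R^p,\quad\text{and}\quad d(g|_\Gamma)=0\ \text{ for each component $\Gamma$ of $\Supp B$ meeting $U$}.
\]
Both conditions are additive, and are unaffected by multiplication by $p$-th powers and by localization.
Hence $\sE$ is a coherent $\sO_X$-submodule of $F_*\sO_X$, where $F$ is the absolute Frobenius morphism.
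For a point $Q\in X$, we denote by $r(Q)$ the dimension of the vector space
\[
\{\,dg(Q)\mid g\in\sE_Q\,\}\subset\Omega_X^1\otimes k(Q).
\]

\begin{lem}\label{lem:rank}
  We have $r(Q)=2$ on a dense open set, and $r(Q)\geq1$ outside a finite set.
\end{lem}

\begin{proof}
  On the open set where $x,y$ are regular and which avoids $\Supp B$, both functions are sections of $\sE$, and $dx,dy$ is a basis of $\Omega_X^1$.
  This proves the first assertion.
  For the second, it suffices to find, for each prime divisor $\Gamma$, a section $g$ of $\sE$ near the generic point of $\Gamma$ such that $dg$ does not vanish identically along $\Gamma$.

  We apply Lemma~\ref{lem:valuation} to $R'=R^p(y)$, whose elements satisfy $g_x=0$.
  In case (a), we take a uniformizer $g\in R'$ of $\Gamma$.
  Then $g|_\Gamma=0$, so $g$ is a section of $\sE$ near the generic point of $\Gamma$, and $dg$ is nonzero there.
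  In case (b), the order of $y$ along $\Gamma$ is divisible by $p$, so $\Gamma\not\subset\Supp B$ by the choice of $x,y$.
  Thus every $g\in R'\cap\sO_{X,\Gamma}$ is a section of $\sE$ near the generic point of $\Gamma$.
  By the lemma, we can choose $g$ so that $g|_\Gamma$ is not a $p$-th power in $k(\Gamma)$.
  Then $d(g|_\Gamma)\neq0$.
\end{proof}

\begin{prop}\label{prop:existence}
  Let $L$ be a divisor such that $\sE\otimes\sO_X(L)$ is generated by global sections.
  Then $H^0(X,\sO_X(pL))$ contains an admissible function.
\end{prop}

\begin{proof}
  By the projection formula, $H^0(X,\sE\otimes\sO_X(L))$ is identified with the set $W$ of those $f\in H^0(X,\sO_X(pL))$ for which $f_0=\lambda^pf$ is locally a section of $\sE$.
  Since $k$ is perfect, $W$ is a vector subspace of $H^0(X,\sO_X(pL))$ for the usual scalar multiplication.
  Every $f\in W$ satisfies \ref{A3} and $f_x\in R^p$.

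  Let $Q\in X$.
  By global generation, each $g\in\sE_Q$ has the form $\sum_ja_j^p\lambda^pf_j$ with $a_j\in\sO_{X,Q}$ and $f_j\in W$.
  Hence
  \[
  dg(Q)=\sum_ja_j(Q)^p\,d(\lambda^pf_j)(Q).
  \]
  It follows that the linear map $W\to\Omega_X^1\otimes k(Q)$ given by $f\mapsto df_0(Q)$ has rank $r(Q)$.
  Since this rank is $2$ at a general point, the linear map $f\mapsto f_x$ is not zero on $W$.
  So a general $f\in W$ satisfies \ref{A1}.

  Finally, consider the closed incidence set
  \[
  \Sigma=\{\,(f,Q)\in W\times X\mid df_0(Q)=0\,\}.
  \]
  Its fiber over $Q$ has dimension $\dim W-r(Q)$.
  By Lemma~\ref{lem:rank}, the locus where $r(Q)=j$ has dimension at most $j$, for $j=0,1,2$.
  Hence $\dim\Sigma\leq\dim W$, and the fiber of $\Sigma$ over a general $f\in W$ is finite.
  This is \ref{A2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  By Remark~\ref{rem:direction}, it is enough to show that, for any smooth projective surface $X$, the construction of \S\ref{sec:cover} yields a smooth surface $Y$ satisfying (a), (b) and (c).

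  Take $x,y$, $B$ and $\sE$ as above.
  Choose an effective divisor $L_0$ such that all coefficients of $B+L_0$ are divisible by $p$, and write $B+(p+1)L_0=pM_0$.
  Let $H$ be an effective ample divisor.
  For a positive integer $n$, the divisors
  \[
  L=L_0+pnH,\qquad M=M_0+(p+1)nH
  \]
  satisfy \eqref{eq:LM}.
  We take $n$ so large that the following hold:
  \begin{enumerate}[label=\textnormal{(\roman*)}]
  \item $\sE\otimes\sO_X(L)$ and $\sO_X(M)$ are generated by global sections;
  \item $L$, $B+pL$ and $pB+(p^2-1)L$ are ample;
  \item $\bigl(pB+(p^2-1)L\bigr)^2>d$.
  \end{enumerate}
  By (i), Proposition~\ref{prop:existence} gives an admissible $f$, and Remark~\ref{rem:transversal} gives a transversal $c$.
  Then $Y=V/D$ is smooth by Proposition~\ref{prop:smooth}.
  Properties (a), (b) and (c) follow from (ii), (iii) and Proposition~\ref{prop:invariants}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
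  (a) The blow-up of $C\times\PP^1$ at $s$ points, where $C$ is a curve of genus $g$, has $c_2=4-4g+s$.
  This takes every integer value.
  For $e\geq3$, the blow-up of $\PP^2$ at $e-3$ points is simply connected with $c_2=e$.
  We apply Theorem~\ref{thm:main} to these surfaces.

  (b) We apply Theorem~\ref{thm:main} to an abelian surface $X$.
  The surface $Y$ has a finite morphism onto the abelian surface $X^{(p^2)}$, so it contains no rational curve.
\end{proof}

\begin{rem}
  By property (c) and \cite[Corollaire~2.8]{DI}, none of the surfaces $Y$ lifts to the ring $W_2(k)$ of Witt vectors of length two.
  By the result on quotients of $\PP^2$ recalled in the introduction, $p^2$ is the least possible degree of a purely inseparable morphism in Theorem~\ref{thm:main}.
\end{rem}

\begin{rem}
  Products of the surfaces $Y_m$ are smooth finite images of $(\PP^2)^n$ with ample canonical divisor.
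  However, the proof of Proposition~\ref{prop:smooth} uses a feature of dimension two, namely that $df$ determines a vector field with the same finite set of zeros.
  We do not know whether $\PP^n$ has a smooth finite image of general type for $n\geq3$.
\end{rem}

\end{document}
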